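\documentclass{amsart}

\usepackage{amssymb,amsfonts,amscd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm1}{Theorem 1}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}

\title[]{Aspherical counterexamples to the Milnor conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Milnor conjecture fails for aspherical manifolds in every dimension $n\ge 5$. Each torsion-free abelian group of rank $k$ is the fundamental group of an open manifold of positive Ricci curvature whose universal cover is diffeomorphic to $\R^{k+4}$.
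\end{abstract}

\maketitle

\section{Introduction}

The Milnor conjecture \cite{Mi}, dating from $1968$, predicts that $\pi_1(M)$ is finitely generated whenever $M$ is an open $n$-manifold with $\Ric_M\ge 0$. It holds for $n=3$ by the work of Schoen--Yau \cite{SY} and Liu \cite{Liu}, and Pan \cite{Pan} gave a second proof using limit spaces. Bru\`e, Naber and Semola \cite{BNS1,BNS2} disproved it for $n\ge 6$, and Wu and Yan \cite{WY} did so for $n=4,5$. In these last two dimensions it remains true when the universal cover has Euclidean volume growth \cite{HH,Hu}.

The fundamental groups in \cite{BNS1,BNS2,WY} are infinite subgroups of $\Q/\Z$. Because they have torsion, the universal covers are not contractible. Torsion is easy to remove: if $\pi_1(X)=\Q/\Z$, then $\Q$ acts freely and properly on $\widetilde X\times\R$ by the diagonal action. This leaves the homotopy type of the universal cover unchanged. On the other hand, the candidate for a counterexample discussed by Shen and Sormani \cite{SS}, the complement of a dyadic solenoid in $S^3$, is aspherical with fundamental group $\Z[1/2]$. To our knowledge, the conjecture has remained open for aspherical manifolds in every dimension $n\ge 4$. We show that it fails even for manifolds covered by $\R^n$.

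\begin{thm1}
Let $\Gamma$ be a torsion-free abelian group of finite rank $k\ge 1$, and let $n\ge k+4$. Then there is an open $n$-manifold $M$ with $\Ric_M>0$ such that $\pi_1(M)\cong\Gamma$ and $\widetilde M$ is diffeomorphic to $\R^n$.
\end{thm1}

Taking $\Gamma=\Q$ or $\Z[1/2]$ gives aspherical counterexamples in all dimensions $n\ge 5$. We do not decide whether there is one in dimension $4$. For $\Gamma=\Z[1/2]$ and $n=5$, we can take $M$ to be the product of the solenoid complement with $\R^2$ (Example \ref{solenoid}). Theorem 1 also determines which abelian groups are fundamental groups of complete aspherical manifolds with $\Ric\ge 0$: they are exactly the torsion-free groups of finite rank. Indeed, asphericity excludes torsion, and Milnor's growth estimate \cite{Mi} bounds the rank.

Our construction can be compared with the key observation in \cite{Pan}. Suppose that $\Gamma=\pi_1(M)$ is torsion free and has infinitely many short generators, of lengths $r_i\to\infty$. Consider an equivariant limit
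\begin{center}
$\begin{CD}
(r_i^{-1}\widetilde M,\tilde x,\Gamma) @>GH>> (\widetilde Y,\tilde y,G)\\
@VVV @VVV\\
(r_i^{-1}M,x) @>GH>> (\widetilde Y/G,y).
\end{CD}$
\end{center}
Pan showed that the orbit $G\cdot\tilde y$ is neither discrete nor connected, and that dimension $3$ leaves no room for such an orbit. The simplest orbit of this kind consists of $p$ parallel copies of $\R^k$, with $G=\R^k\times\Z_p$. We build $M$ by placing a block with this local symmetry at each of a sequence of scales. The identity component $\R^k$ appears as a small flat torus in $M$, and each block replaces the lattice of this torus by one containing it with index $p$.

Each block leaves behind a holonomy, a rotation of order $p$ of a sphere, which has to be removed before the next block is attached. The scheme of an equivariant cobordism, a mapping torus and a cylinder that removes the holonomy is due to Wu and Yan \cite{WY}, and it develops the branching and untwisting of \cite{BNS1}. They start by filling their circle with a disc, which produces the torsion. We cannot fill the torus. Positive Ricci curvature then makes it shrink, as in Nabonnand's example \cite{Nab}, while the sphere grows. The curvature cost of changing the holonomy is governed by the ratio of the length of the rotation orbits to the size of the torus, and this ratio becomes large.

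The main new ingredient, Lemma \ref{untwist}, overcomes this. We use a rotation whose fixed set has codimension $2$. We shrink its orbits until they are much shorter than the torus, while the other directions of the sphere keep growing. We then remove the holonomy and let the sphere become round again. The remaining ingredients adapt Perelman's necks \cite{Pe}, the slowly varying cones of Colding--Naber \cite{CN}, and the cobordisms of \cite{WY}. We include their proofs in the form that we need.

\section{Proof of Theorem 1}

We use two known results. Second fundamental forms of boundaries are taken with respect to the outward normal $N$, so that $\II>0$ for a Euclidean ball.

\begin{thm}\cite{Pe}\label{glue}
Let $M_1,M_2$ be manifolds with $\Ric>0$, glued by an isometry between compact unions of boundary components. Suppose that $\II_1+\II_2>0$ along the gluing locus. Then $M_1\cup M_2$ has a smooth metric with $\Ric>0$ that agrees with the given metrics outside any prescribed neighborhood of the gluing locus. If a finite group acts isometrically on $M_1$ and $M_2$, compatibly with the gluing, then this metric can be chosen invariant.
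\end{thm}

A detailed proof is given in \cite{BWW}. The smoothing only involves the normal variable, which gives the last assertion; see also \cite[Section 3]{WY}.

\begin{thm}\cite{Br,St}\label{cells}
A smooth manifold of dimension $n\ge 5$ that is an increasing union of open sets homeomorphic to $\R^n$ is diffeomorphic to $\R^n$.
\end{thm}

We also need two standard curvature formulas. For a metric $dt^2+g_t$, put $L=\frac12 g_t^{-1}\partial_tg_t$. Then for $X$ tangent to the slices,
\begin{equation}\label{slices}
\begin{aligned}
\Ric(\partial_t,\partial_t)&=-\partial_t\tr L-\tr L^2,\\
\Ric(\partial_t,X)&=(\operatorname{div}L-d\tr L)(X),\\
\Ric(X,X)&=\Ric_{g_t}(X,X)-\langle(\partial_tL+(\tr L)L)X,X\rangle.
\end{aligned}
\end{equation}
For a warped product $g+c^2e^{2\delta u}|dz|^2$ with fiber $\R^k$, the mixed Ricci curvatures vanish. The Ricci tensor on the base and its eigenvalue on the fiber are
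\begin{equation}\label{warp}
\Ric_g-k\delta(\Hess u+\delta\,du\otimes du)\qquad\text{and}\qquad-\delta(\Delta u+k\delta|\nabla u|^2).
\end{equation}
In particular, if the base is compact with $\Ric_g>0$ and $\Delta u<0$, then the warped product has $\Ric>0$ for all small $\delta>0$ and all $c>0$.

From now on $m=n-k-1\ge 3$. For a lattice $\Lambda\subset\R^k$ we put $T_\Lambda=\R^k/\Lambda$. We write the points of $S^m\subset\R^{m-1}\times\C$ as $(\omega\cos\theta,e^{i\varphi}\sin\theta)$, where $\omega\in S^{m-2}$ and $\theta\in[0,\pi/2]$. A linear form $\ell$ on $\R^k$ is also regarded as a constant $1$-form on $T_\Lambda$.

\begin{defn}
A boundary component $S^m\times T_\Lambda$ is \emph{standard} with \emph{twist} $\ell$, \emph{radius} $R$ and \emph{ratio} $c$ if its metric is $g_S+g_T$, where
$$g_S=R^2\left(d\theta^2+\cos^2\theta\,g_{S^{m-2}}+\sin^2\theta\,(d\varphi+\ell)^2\right),\qquad g_T=R^2c^2|dz|^2.$$
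It has \emph{slopes} $(\alpha,\beta)$ if $R\cdot\II=\alpha g_S+\beta g_T$, and slopes \emph{at least} $(\alpha,\beta)$ if $R\cdot\II\ge\alpha g_S+\beta g_T$.

A Riemannian manifold $W=D^{m+1}\times T_\Lambda$ is \emph{$\Lambda$-admissible} if $\Ric_W>0$ and $\partial W$ is standard with twist $0$ and slopes at least $(\alpha,\beta)$, where $\alpha>\kappa$ and $\beta>-\kappa/(4k)$ for some $\kappa\in(0,1)$.
\end{defn}

Twist, ratio and slopes are scale invariant. Consider two standard boundaries with the same lattice, twist and ratio, and with slopes at least $(\alpha,\beta)$ and $(\alpha',\beta')$. If $\alpha+\alpha'>0$ and $\beta+\beta'>0$, then Theorem \ref{glue} glues them after one of the two manifolds is rescaled.

Theorem 1 follows by iterating the next statement.

\begin{prop}\label{step}
Let $\Lambda\subset\Lambda'$ be lattices in $\R^k$ with $\Lambda'/\Lambda$ cyclic of order $p\ge 2$. Every $\Lambda$-admissible $W$ embeds in the interior of a $\Lambda'$-admissible $W'$ so that\\
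(1) the two metrics on $W$ agree outside a prescribed neighborhood of $\partial W$;\\
(2) the induced map on fundamental groups is the inclusion $\Lambda\subset\Lambda'$;\\
(3) the interior of $W'-W$ contains a compact collar of width $1$ separating $\partial W$ from $\partial W'$.
\end{prop}

We obtain $W'$ by attaching three pieces to $W$.\\
\noindent\textit{Step 1. A collar that makes the slope of the torus almost zero} (Lemma \ref{collar});\\
\textit{Step 2. A block that replaces $\Lambda$ by $\Lambda'$ and creates a twist} (Lemma \ref{block});\\
\textit{Step 3. A cylinder that removes the twist} (Lemma \ref{untwist}).

\begin{lem}\label{collar}
Let $\kappa\in(0,1)$, $c>0$ and $\rho_1>1$. There is a metric with $\Ric>0$ on $[0,t_1]\times S^m\times T_\Lambda$, of width $t_1\ge\rho_1-1$, whose two boundary components are standard with twist $0$. The inner one has radius $1$, ratio $c$ and slopes $(-\kappa,\kappa/(4k))$. The outer one has slopes at least $(\kappa/2,-1/\rho_1)$. The same metric extends to a complete end $[0,\infty)\times S^m\times T_\Lambda$ with $\Ric>0$.
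\end{lem}

\begin{proof}
Put $\beta=1/(4k)$. Consider $dt^2+\rho^2g_{S^m}+h^2|dz|^2$, where $\rho(0)=1$, $h(0)=c$, and
$$\rho'=v:=\frac\kappa2\Big(1+\frac1\rho\Big),\qquad \frac{h'}{h}=H:=-\frac{\beta v}{\rho^2}.$$
Then $\kappa/2<v\le\kappa$ and $\kappa/(2\rho)\le v/2$. Hence
$$-\frac{\rho''}{\rho}=\frac{\kappa v}{2\rho^3}\ge\frac{v^2}{2\rho^3},\qquad H'=\frac{\beta\kappa v}{2\rho^4}+\frac{2\beta v^2}{\rho^3}\le\frac{5\beta v^2}{2\rho^3},\qquad H^2\le\frac{\beta^2v^2}{\rho^3}.$$
By \eqref{slices}, the Ricci eigenvalues in the radial, torus and sphere directions are
\begin{align*}
-m\frac{\rho''}{\rho}-k(H'+H^2)&\ge\frac{v^2}{\rho^3}\Big(\frac m2-\frac14\Big(\frac52+\beta\Big)\Big)>0,\\
-H'-kH^2-mH\frac v\rho&\ge\frac{\beta v^2}{\rho^3}\Big(m-\frac52-\frac14\Big)>0,\\
-\frac{\rho''}{\rho}+(m-1)\frac{1-v^2}{\rho^2}-kH\frac v\rho&>0.
\end{align*}
Define $t_1$ by $\rho(t_1)=\rho_1$. Since $v<1$, we have $t_1\ge\rho_1-1$. With respect to $\partial_t$, the slopes of a slice are $(v,-\beta v/\rho)$, which gives the boundary conditions.
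\end{proof}

Steps 2 and 3 both use one family of metrics on spheres. For $q\in(0,1/2)$ and $\mu\ge 0$, put $\psi(x)=x(1+\mu x^2)^{-q}$ and define on $S^m$
$$\sigma_{q,\mu}=d\theta^2+\cos^2\theta\,g_{S^{m-2}}+\psi(\sin\theta)^2d\varphi^2.$$
With $x=\sin\theta$, this differs from the round metric $\sigma_{q,0}$ by a smooth function of $x^2$ times $(x^2d\varphi)^2$. It is therefore smooth. Its volume $V_q(\mu)$ decreases to $0$ as $\mu\to\infty$. We put
$$w=\frac{\mu x^2}{1+\mu x^2},\qquad A=2qw,\qquad B=(1-A)+2(1-w).$$
Then $0\le A\le 2q$ and $B>0$, and differentiation gives
\begin{equation}\label{psi}
x\psi'/\psi=1-A,\qquad x\,\partial_xA=2A(1-w),\qquad x^2\psi''/\psi=-AB.
\end{equation}

\begin{lem}\label{sphere}
$\Ric_{\sigma_{q,\mu}}\ge(m-1)(1-2q)\,\sigma_{q,\mu}+AB\cot^2\theta\,d\theta^2$.
\end{lem}

\begin{proof}
The metric is a warped product with circle fiber over the round hemisphere $(S^{m-1}_+,g)$, on which $\Hess x=-xg$. By \eqref{psi},
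$$-\Hess\psi/\psi=(1-A)g+AB\cot^2\theta\,d\theta^2.$$
So the Ricci tensor is $(m-1-A)g+AB\cot^2\theta\,d\theta^2$ on the base. Its eigenvalue on the fiber is $(m-1)(1-A)+AB\cot^2\theta$.
\end{proof}

The next lemma is a version of the construction in \cite[Section 2]{CN}.

\begin{lem}\label{path}
Let $\sigma_s$, $s\in[0,1]$, be a smooth path of metrics on $S^m$ of equal total volume, all invariant under a finite group $Z$. Suppose that $\Ric_{\sigma_s}\ge(m-1)a_1^2\sigma_s$, and let $0<a_0<a_1$. Then $[0,1]\times S^m$ has a $Z$-invariant metric with $\Ric>0$ whose boundary metrics are $R_0^2\sigma_0$ and $R_1^2\sigma_1$ for some $R_0,R_1>0$. Its principal curvatures are greater than $-a_1/R_0$ at the first end and greater than $a_0/R_1$ at the second.
\end{lem}

\begin{proof}
We first apply Moser's trick. Let $u_s$ be the solution with mean zero of $\Delta_{\sigma_s}u_s=-\frac12\tr(\sigma_s^{-1}\partial_s\sigma_s)$. The flow $\Phi_s$ of $\nabla u_s$ commutes with $Z$, and the metrics $\Phi_s^*\sigma_s$ have a common volume form. It suffices to treat this new path, because the isotopy can be undone by a diffeomorphism of the cylinder. So we assume that $\tr(\sigma_s^{-1}\partial_s\sigma_s)=0$.

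Choose $a\in(a_0,a_1)$ and $\delta>0$ with $ae^{-\delta}>a_0$. For large $T$ and $t\in[1,e^T]$, consider
$$dt^2+\rho(t)^2\sigma_{s(t)},\qquad \rho(t)=at^{1-\delta/T},\qquad s(t)=T^{-1}\log t.$$
We have $ae^{-\delta}\le\rho/t\le a$ and $L=(\rho'/\rho)I+S$. Here $S$ is trace free, $tS$ is $O(T^{-1})$ in $C^1(S^m)$, and $t^2\partial_tS=O(T^{-1})$. For a unit vector $X$ tangent to a slice, \eqref{slices} gives
\begin{align*}
t^2\Ric(\partial_t,\partial_t)&=m\delta T^{-1}+O(T^{-2}),\\
t^2\Ric(\partial_t,X)&=O(T^{-1}),\\
t^2\Ric(X,X)&\ge(m-1)(a_1^2-a^2)a^{-2}+O(T^{-1}).
\end{align*}
Thus $\Ric>0$ for large $T$. Moreover $\rho L=\rho'I+O(T^{-1})$, so the eigenvalues of $\rho L$ lie in $(a_0,a_1)$ for large $T$.
\end{proof}

Let $\Z_p\subset S^1$ act on $D^{m+1}\subset\R^{m-1}\times\C$ by rotating the factor $\C$.

\begin{lem}\label{pants}
For every $p\ge 2$ and $\lambda>0$, there is a compact $(m+1)$-manifold $P$ with $\Ric>0$ and an isometric $\Z_p$-action such that\\
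(1) $\partial P$ consists of $p$ inner components, permuted cyclically, and one outer component;\\
(2) the inner components are unit round spheres with principal curvatures at least $-\lambda$;\\
(3) the outer component is round, with $\II>0$;\\
(4) filling the inner components with standard balls gives a manifold equivariantly diffeomorphic to $D^{m+1}$, by a map that is a homothety on the outer boundary.
\end{lem}

\begin{proof}
Give $S^{m+1}\subset\R^m\times\C$ the metric $\sigma_{q,\mu}$, which has $\Ric>0$ by Lemma \ref{sphere} applied in dimension $m+1$. For $o\in S^{m-1}\times\{0\}$, let $D(o,r)$ be the ball of radius $r$ about $o$ in the round metric. In round polar coordinates at $o$, our metric is
$$dr^2+\sin^2r\cdot\sigma_{q,\mu\sin^2r}.$$
By \eqref{psi}, the principal curvatures of $\partial D(o,r)$ are $\cot r$ and $(1-A)\cot r$. They lie in $(0,\cot r]$ when $r<\pi/2$.

Let $e_1,\dots,e_m$ be the standard basis of $\R^m$, and let $\Z_p$ rotate the $(e_1,e_2)$-plane. This action is isometric, and it fixes $o_0=e_m$ since $m\ge 3$. Let $o_1,\dots,o_p$ be the orbit of $e_m\cos\frac\pi8+e_1\sin\frac\pi8$. Fix $r<\pi/8$ so that the closed balls $D(o_j,r)$ are disjoint, and then fix $q$ with $1-2q>\cos^2r$. Let $P_0$ be $D(o_0,\pi/4)$ with the interiors of these $p$ balls removed.

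Put $\mu_r=\mu\sin^2r$ and
$$\sigma_s=\big(V_q(\mu_r)/V_q(s\mu_r)\big)^{2/m}\sigma_{q,s\mu_r}.$$
These metrics have equal volume. The scaling factor is at most $1$, so $\Ric_{\sigma_s}\ge(m-1)(1-2q)\sigma_s$. Apply Lemma \ref{path} with $a_0=\cos r$ and $a_1=\sqrt{1-2q}$, and scale the result so that $R_1=\sin r$. Its second end is isometric to $\partial D(o_j,r)$ and has principal curvatures greater than $\cot r$. By Theorem \ref{glue} we can attach a copy of this cylinder to each inner boundary of $P_0$, equivariantly.

The free end of each cylinder is round of radius $R_0\lambda_\mu$, where $\lambda_\mu=(V_q(\mu_r)/V_q(0))^{1/m}$. Its principal curvatures exceed $-1/R_0$. After rescaling it to radius $1$, they exceed $-\lambda_\mu$. We fix $\mu$ so large that $\lambda_\mu\le\lambda$.

The outer boundary of $P_0$ has $\II>0$, and its metric is a multiple of $\sigma_{q,\mu/2}$. Join it to a round metric by multiples of $\sigma_{q,(1-s)\mu/2}$ of constant volume. These metrics are $\Z_p$-invariant with positive Ricci curvature, so Lemma \ref{path} applies for all small $a_1$, with $a_0=a_1/2$. Scale the cylinder so that $R_0=1$. If $a_1$ is less than the principal curvatures of the outer boundary, we can attach it equivariantly. A final rescaling gives (1)--(3).

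We have only attached collars to $P_0$, and $\Z_p$ acts linearly on $D(o_0,\pi/4)$ in polar coordinates. An orthogonal change of coordinates takes the $(e_1,e_2)$-plane to the factor $\C$, and (4) follows.
\end{proof}

Now let $\Lambda\subset\Lambda'$ be as in Proposition \ref{step}. Since $\Lambda'$ is free abelian, there is a linear form $\ell$ on $\R^k$ such that $\xi\mapsto e^{i\ell(\xi)}$ maps $\Lambda'$ onto $\Z_p$ with kernel $\Lambda$. Then $\Lambda'$ acts freely and cocompactly on $P\times\R^k$ by
$$\xi\cdot(y,z)=(e^{i\ell(\xi)}y,z+\xi).$$
Let $Q$ be the quotient. Its inner boundary is $S^m\times T_\Lambda$. We identify its outer boundary with $S^m\times T_{\Lambda'}$ by
\begin{equation}\label{trivialize}
(y,z)\mapsto(e^{-i\ell(z)}y,z).
\end{equation}

\begin{lem}\label{block}
Given $\lambda>0$, there is $\kappa'>0$ with the following property. For every $\eta>0$ there is $\beta>0$ such that, for every $c>0$, $Q$ has a metric with $\Ric>0$ and standard boundaries, where\\
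(1) the inner boundary has twist $0$, ratio $c$ and slopes at least $(-\lambda,\beta)$;\\
(2) the outer boundary has twist $\ell$ and slopes at least $(\kappa',-\eta)$.
\end{lem}

\begin{proof}
Take $P$ from Lemma \ref{pants}. Let $R$ be the radius of its outer boundary, and let $\kappa'/R$ be the least principal curvature there. Let $u_0$ be the harmonic function on $P$ equal to $0$ on the inner components and to $-1$ on the outer one. By the Hopf lemma, $\partial_Nu_0>0$ on the inner components. Add to $u_0$ a small positive multiple of the solution of $\Delta u_1=-1$, $u_1|_{\partial P}=0$. This gives a $\Z_p$-invariant function $u$ with the same boundary values, with $\Delta u<0$, and with $\partial_Nu>0$ on the inner components.

The metric $g_P+c^2e^{2\delta u}|dz|^2$ descends to $Q$. By \eqref{warp}, it has $\Ric>0$ for small $\delta>0$, independently of $c$. Its boundaries are standard, and \eqref{trivialize} replaces $d\varphi$ by $d\varphi+\ell$ on the outer one. In the directions of $\R^k$, the principal curvature of each boundary is $\delta\,\partial_Nu$. Fix $\delta$ so small that also $R\delta|\partial_Nu|\le\eta$ on the outer component. Let $\beta$ be the minimum of $\delta\,\partial_Nu$ on the inner components.
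\end{proof}

We come to the main lemma. Its point is that the initial slopes are chosen independently of the ratio $c$, which may be arbitrarily small. Put $\varepsilon=1/(100k)$.

\begin{lem}\label{untwist}
There is $T_*=T_*(m,k)>1$ such that the following holds for every $t_0\ge T_*$, every lattice $\Lambda'$, every linear form $\ell$ and every $c>0$. For some $t_1>t_0$, there is a metric with $\Ric>0$ and standard boundaries on $[t_0,t_1]\times S^m\times T_{\Lambda'}$, where\\
(1) the inner boundary has twist $\ell$, ratio $c$ and slopes $(-\frac23t_0^{-1/3},\varepsilon t_0^{-1/3})$;\\
(2) the outer boundary has twist $0$ and slopes $(\frac23t_1^{-1/3},-\varepsilon t_1^{-1/3})$.
\end{lem}

\begin{proof}
We take $q=1/3$, so that $0\le A\le 2/3$. For functions $\mu(t)\ge 0$ and $b(t)$ to be chosen, put
$$\rho=t^{2/3},\qquad h=c\,t_0^{2/3}(t/t_0)^{-\varepsilon},\qquad f=\rho\,\psi=\rho\sin\theta\,(1+\mu\sin^2\theta)^{-1/3},$$
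$$g_b=dt^2+\rho^2(d\theta^2+\cos^2\theta\,g_{S^{m-2}})+f^2(d\varphi+b\,\ell)^2+h^2|dz|^2.$$
This metric is smooth because $f^2$ and $f^2d\varphi$ are. Suppose that $\mu=0$ near both ends, $b=1$ near $t_0$, and $b=0$ near $t_1$. Then (1) and (2) hold, and it remains to arrange $\Ric>0$. We compute on $0<\theta<\pi/2$; our estimates extend to the whole manifold by continuity. A dot denotes differentiation in $\tau=\log t$.

\textit{The untwisted metric.} We first take $b=0$. The slices are $\rho^2\sigma_{1/3,\mu}+h^2|dz|^2$. The eigenvalues of $tL$ are $2/3$ with multiplicity $m-1$, $a:=\dot f/f$ with multiplicity $1$, and $-\varepsilon$ with multiplicity $k$. Let $E_\theta=\rho^{-1}\partial_\theta$. Let $X_S$ be tangent to the sphere and $X_T$ to the torus. By \eqref{slices} and Lemma \ref{sphere},
\begin{equation}\label{ricci}
\begin{aligned}
t^2\Ric(\partial_t,\partial_t)&=\tfrac29(m-1)+a(1-a)-\dot a-k\varepsilon(1+\varepsilon),\\
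t\rho\,\Ric(\partial_t,E_\theta)&=-\partial_\theta\dot\psi/\psi,\\
\Ric(X_S,X_S)&\ge\Big(\frac{2}{3\rho^2}-\frac{C}{t^2}\Big)|X_S|^2+\frac{AB\cot^2\theta}{\rho^2}\langle X_S,E_\theta\rangle^2,\\
t^2\Ric(X_T,X_T)&=\varepsilon\big(\tfrac23(m-1)+a-k\varepsilon-1\big)|X_T|^2.
\end{aligned}
\end{equation}
All other mixed terms vanish. The constant $C$ depends only on $m$ and $k$, provided that $|a|\le1$ and $|\dot a|\le 2$.

We claim that there are $\delta_0>0$ and $T_*>1$, depending only on $m$ and $k$, such that
\begin{equation}\label{margin}
\Ric_{g_0}\ge\frac{\varepsilon}{4t^2}\,g_0
\end{equation}
at every $t\ge T_*$ where one of the following holds:
\begin{itemize}
\item[(a)] $\mu>0$, and $\nu:=\dot\mu/(2\mu)$ satisfies $-\frac12\le\nu\le\frac{11}{10}$ and $|\dot\nu|\le\frac1{20}$;
\item[(b)] $|\mu|+|\dot\mu|+|\ddot\mu|\le\delta_0$.
\end{itemize}

In case (a), we have $\dot\psi/\psi=-\nu A$ and $\dot A=2\nu A(1-w)$. Together with \eqref{psi}, this gives
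$$a=\tfrac23-\nu A,\qquad-\dot a=\dot\nu A+2\nu^2A(1-w),\qquad-\partial_\theta\dot\psi/\psi=\nu AB\cot\theta.$$
In particular $-\frac1{15}\le a\le 1$ and $|\dot a|\le 2$. As $m\ge3$, the last line of \eqref{ricci} is at least
$$\varepsilon\big(\tfrac13-\tfrac1{15}-\tfrac1{100}\big)|X_T|^2\ge\tfrac\varepsilon4|X_T|^2.$$
Write $X=X_t\partial_t+X_S+X_T$ and $X_\theta=\langle X_S,E_\theta\rangle$. We absorb the mixed term in the square $AB(\nu X_t/t+X_\theta\cot\theta/\rho)^2\ge0$. The coefficient of $X_t^2/t^2$ that remains is
\begin{align*}
t^2\Ric(\partial_t,\partial_t)-\nu^2AB&=\tfrac29m-A\big(\nu^2-\tfrac\nu3-\dot\nu\big)-k\varepsilon(1+\varepsilon)\\
&\ge\tfrac23-\tfrac23\cdot\tfrac9{10}-\tfrac{101}{10000}\ge\tfrac1{20}.
\end{align*}
Here we used $\nu^2-\nu/3\le253/300$ on $[-\frac12,\frac{11}{10}]$. Therefore
\begin{equation}\label{form}
\Ric(X,X)\ge\frac{X_t^2}{20t^2}+\Big(\frac1{2\rho^2}-\frac C{t^2}\Big)|X_S|^2+\frac{\varepsilon}{4t^2}|X_T|^2.
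\end{equation}

In case (b), we use $\dot\psi/\psi=-\frac13\dot\mu\sin^2\theta/(1+\mu\sin^2\theta)$. The quantities $a-\frac23$, $\dot a$ and $\partial_\theta\dot\psi/\psi$ are all $O(\delta_0)$, uniformly in $\theta$. So \eqref{ricci} gives \eqref{form} again if $\delta_0$ is small. Since $\rho^2=t^{4/3}$, \eqref{form} implies \eqref{margin} for large $t$. This proves the claim.

\textit{The effect of the twist.} Choose orthonormal coordinates on $\R^k$ with $\ell=|\ell|\,dz_1$. We view $g_b$ as a metric on a circle bundle, with fiber length $2\pi f$ and curvature form $F=b'|\ell|\,dt\wedge dz_1$. The base metric and $f$ do not depend on $b$. Let $U$ be the unit vertical vector and let $X,Y$ be horizontal. The standard formulas for such a bundle show that $F$ contributes
$$\tfrac12f^2|F|^2,\qquad-\tfrac12f^2\langle\iota_XF,\iota_YF\rangle,\qquad\pm\tfrac12f^{-2}\,d^*(f^3F)(X)$$
to $\Ric(U,U)$, $\Ric(X,Y)$ and $\Ric(U,X)$ respectively.

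Put $\zeta=|\ell|b'f/h$, and let $E_1$ be the horizontal lift of $h^{-1}\partial_{z_1}$. In the adapted orthonormal frames, the Ricci tensor of $g_b$ thus differs from that of $g_0$ only in the following entries. The diagonal entries for $U$, $\partial_t$ and $E_1$ change by $\pm\zeta^2/2$, and
$$\Ric(U,E_1)=\pm\frac12\Big(\partial_t\zeta+\frac\zeta t\big(\tfrac23(m-1)+2a-(k-1)\varepsilon\big)\Big).$$
Fix a smooth function $b_0$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, and let $b=b_0(\tau-\tau_*)$. Since $|a|\le1$, we have $t|\zeta|+t^2|\partial_t\zeta|\le C'|\ell|f/h$ for a universal constant $C'$. Hence there is $\delta_1=\delta_1(m,k)>0$ such that \eqref{margin} implies $\Ric_{g_b}\ge\varepsilon g_b/(8t^2)$, provided that
\begin{equation}\label{short}
|\ell|f/h\le\delta_1\qquad\text{for }\tau\in[\tau_*,\tau_*+1].
\end{equation}

\textit{The choice of $\mu$.} Put $\tau_j=\log t_j$. We take $\mu=\chi e^{2v}$. Here $\chi(\tau)$ is a cutoff of fixed shape that vanishes near $\tau_0$ and $\tau_1$ and equals $1$ on $[\tau_0+1,\tau_1-1]$. Let $\dot v=11/10$ on $[\tau_0,\tau_*+1]$, and choose $v(\tau_0)$ so negative that (b) holds on $[\tau_0,\tau_0+1]$.

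On $[\tau_0+1,\tau_*+1]$, $\mu$ is a constant multiple of $t^{11/5}$. Consequently
$$f/h\le\rho\mu^{-1/3}/h=C''t^{-1/15+\varepsilon},$$
where $C''$ does not depend on $\tau_*$. As $\varepsilon<1/15$, we can fix $\tau_*>\tau_0+1$ so large that \eqref{short} holds.

After $\tau_*+1$, let $\dot v$ decrease to $-1/2$ with $|\ddot v|\le1/20$, and then keep it equal to $-1/2$. Thus $v\to-\infty$, and we can take $\tau_1$ so large that (b) holds on $[\tau_1-1,\tau_1]$. Condition (a) holds on $[\tau_0+1,\tau_1-1]$. Therefore $\Ric_{g_b}>0$ everywhere.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Let $R$ be the radius of $\partial W$, and let $\kappa$ be as in the definition of admissibility. We choose the constants in the following order.
\begin{enumerate}
\item[(i)] Let $\kappa'$ be given by Lemma \ref{block} for $\lambda=\kappa/4$.
\item[(ii)] Choose $t_0\ge T_*$ with $\frac23t_0^{-1/3}<\kappa'$.
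\item[(iii)] Let $\beta$ be given by Lemma \ref{block} for $\eta=\frac12\varepsilon t_0^{-1/3}$.
\item[(iv)] Choose $\rho_1>\max\{1/\beta,\,1+3/R\}$.
\end{enumerate}
Attach to $W$ the collar of Lemma \ref{collar}, then $Q$, and then the cylinder of Lemma \ref{untwist}. Each lemma allows an arbitrary inner ratio, so each piece can be chosen and rescaled to match the preceding boundary.

At $\partial W$ the slopes have positive sums by admissibility. At the other two gluing hypersurfaces, the lower bounds for the slopes are
$$(\kappa/2,-1/\rho_1)\quad\text{and}\quad(-\kappa/4,\beta),$$
$$(\kappa',-\eta)\quad\text{and}\quad(-\tfrac23t_0^{-1/3},\varepsilon t_0^{-1/3}).$$
These have positive sums as well. Theorem \ref{glue} gives a manifold $W'$ with $\Ric>0$ satisfying (1). The rescaled collar has width at least $3$, and we smooth only near its ends, which gives (3). The boundary of $W'$ is standard with twist $0$. Its slopes satisfy the admissibility inequalities with $\frac12t_1^{-1/3}$ in place of $\kappa$, because $\varepsilon<1/(8k)$.

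It remains to identify $W'$. Attaching $W=D^{m+1}\times T_\Lambda$ and its collar to $Q$ amounts to filling the $p$ inner components of $P$ with standard balls before taking the quotient. By Lemma \ref{pants}(4), the result is $(D^{m+1}\times\R^k)/\Lambda'$. Formula \eqref{trivialize} identifies this with $D^{m+1}\times T_{\Lambda'}$, compatibly with our coordinates on the boundary. The last piece is a collar, so $W'$ is $\Lambda'$-admissible. The projection $W'\to T_{\Lambda'}$ restricts on $W$ to the composition $W\to T_\Lambda\to T_{\Lambda'}$, which proves (2).
\end{proof}

\begin{proof}[Proof of Theorem 1]
Regard $\Gamma$ as a subgroup of $\Q^k\subset\R^k$ containing $\Lambda_0=\Z^k$. Let $(D^{m+1},g)$ be a round spherical cap of radius $\pi/4$, and let $u$ be the cosine of the distance to its center. By \eqref{warp}, the metric $g+e^{2\delta u}|dz|^2$ on $W_0=D^{m+1}\times T_{\Lambda_0}$ has $\Ric>0$ for small $\delta>0$. Its slopes are $(1/\sqrt2,-\delta/2)$, so $W_0$ is $\Lambda_0$-admissible for small $\delta$.

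If $\Gamma$ is finitely generated, we may take $\Lambda_0=\Gamma$ and attach the complete end of Lemma \ref{collar} to $W_0$. Otherwise, by adjoining one element at a time, we write $\Gamma$ as a union of lattices $\Lambda_0\subset\Lambda_1\subset\cdots$ with each $\Lambda_{i+1}/\Lambda_i$ cyclic and nontrivial. Proposition \ref{step} gives $\Lambda_i$-admissible manifolds $W_0\subset W_1\subset\cdots$. At each stage we confine the change of metric on $W_i$ to a neighborhood of $\partial W_i$ that misses $W_{i-1}$ and the separating collars already built. The metrics then stabilize on compact sets, and define a metric with $\Ric>0$ on $M=\bigcup W_i$.

A curve that leaves every compact set crosses infinitely many disjoint collars of width $1$. Hence $M$ is complete. By Proposition \ref{step}(2), $\pi_1(M)=\bigcup\Lambda_i=\Gamma$, and each $\pi_1(W_i)$ injects into $\pi_1(M)$.

Fix a point of $\widetilde M$ over the interior of $W_0$. Let $\Omega_i$ be the component through this point of the preimage of the interior of $W_i$. It is the universal cover of that interior, so it is diffeomorphic to $\R^n$. The sets $\Omega_i$ increase. They exhaust $\widetilde M$, since every path in $M$ lies in the interior of some $W_i$. By Theorem \ref{cells}, $\widetilde M$ is diffeomorphic to $\R^n$.
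\end{proof}

\begin{exmp}\label{solenoid}
Let $\Sigma$ be the dyadic solenoid complement of \cite{SS}. It is an increasing union of solid tori, each lying in the interior of the next with winding number $2$. By \cite{Liu,Pan}, it has no complete metric with $\Ric\ge0$. We show that for $n\ge 5$, the product $\Sigma\times\R^{n-3}$ is diffeomorphic to the manifold $M$ constructed above from $\Lambda_i=2^{-i}\Z$. In particular, $\Sigma\times\R^2$ has a complete metric with $\Ric>0$.

Like $M=\bigcup W_i$, the product is an increasing union of copies $U_i$ of $S^1\times D^{n-1}$, each in the interior of the next. We choose generators of the groups $\pi_1(W_i)$ and $\pi_1(U_i)$ so that all inclusions induce multiplication by $2$. Both manifolds are orientable with $H_2(\,\cdot\,;\Z_2)=0$, so we can fix orientations and spin structures on them.

Call a diffeomorphism $W_i\to U_i$ compatible if it preserves the orientation, the generator and the spin structure. Such maps exist, because twisting by the nontrivial loop in $SO(n-1)$ exchanges the two spin structures on $S^1\times D^{n-1}$. Let $F_i\colon W_i\to U_i$ and $F\colon W_{i+1}\to U_{i+1}$ be compatible. The embeddings $F_i$ and $F|_{W_i}$ of $W_i$ into $U_{i+1}$ have homotopic core circles, which are isotopic since $n\ge4$. Their framings agree in $\pi_1(SO(n-1))=\Z_2$, because both embeddings preserve the spin structure. By the uniqueness of tubular neighborhoods and isotopy extension, $F$ is isotopic to a compatible $F_{i+1}$ that extends $F_i$. The union of the maps $F_i$ is the required diffeomorphism.
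\end{exmp}

\end{document}
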